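# Gluing anti-self-dual metrics without vanishing hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gluing theorem of Donaldson–Friedman, Floer and Kovalev–Singer requires two anti-self-dual (ASD) orbifolds with vanishing obstruction spaces. We show that if the obstruction spaces have total dimension $d$, the connected sum carries an ASD metric after $k$ copies of $S^1\times S^3$ are added, for every $k\ge 2d$. We then remove the ASD hypothesis as well: every closed oriented 4-manifold of negative signature carries an ASD metric after sufficiently many copies of $S^1\times S^3$ are added. We also prove Taubes's theorem with $\overline{\mathbb{CP}}{}^2$ replaced by any unobstructed ASD manifold of nonzero signature.

## 1. Introduction

Unless stated otherwise, an *orbifold* is compact, oriented and four-dimensional, with isolated singularities. A metric is ASD if $W^+=0$. Its obstruction space $H^2$ is the cokernel of the linearization of $W^+$. Two points are *complementary* if their local groups are conjugate by an orientation-reversing element of $O(4)$. A connected sum can be formed at any such pair. Put
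$$\mathcal E_\pm(g)=\int_M|W^\pm|^2,\qquad \tau(M)=\frac{\mathcal E_+(g)-\mathcal E_-(g)}{48\pi^2}.$$
By Chern–Weil theory $\tau(M)$ is independent of $g$. For a manifold it is the signature.

### Known results

Theorem A of Kovalev and Singer [KS1] says that if $X_1,X_2$ are ASD orbifolds with $H^2=0$, then their connected sum at complementary points admits an ASD metric. It extends work of Donaldson–Friedman [DF], Floer [F] and LeBrun–Singer [LS]. Theorem B of [KS1] is the analogue for cylindrical ends. The full proofs are in [KS2], with a gap repaired by Ache and Viaclovsky [AV].

When $H^2\neq0$, these methods leave a finite-dimensional equation. It has been solved in special cases, such as $K3\#3\overline{\mathbb{CP}}{}^2$ [DF]. The general result without vanishing hypotheses is Taubes's theorem [T]: for every closed oriented 4-manifold $M$, the sum $M\#k\overline{\mathbb{CP}}{}^2$ is ASD for large $k$. It gives no explicit bound on $k$, and the stabilization changes the intersection form and destroys any spin structure. A version with cylindrical ends is sketched in [KS2].

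Malchiodi and Malizia [MM1, MM2] proved that connected sums can strictly lower the Weyl energy. In particular, adding $S^1\times S^3$ lowers the energy of a metric that is neither self-dual nor ASD.

### New results

Call a closed connected manifold $N$ *admissible* if either $N=S^1\times S^3$, or $\tau(N)\ne0$ and $N$ has an ASD metric with $H^2=0$. Copies of $N$ are always attached at smooth points.

**Theorem 1.** *Let $X_1,X_2$ be connected ASD orbifolds with complementary points $x_1,x_2$, and let $d=\dim H^2(X_1)+\dim H^2(X_2)$. For every admissible $N$ and every $k\ge 2d$, the orbifold*
$$(X_1,x_1)\,\#\,(X_2,x_2)\,\#\,kN$$
*admits an ASD metric.*

The case $d=k=0$ is Theorem A of [KS1]. If we do not ask for a bound on $k$, no ASD metric is needed at the start.

**Theorem 2.** *Let $M$ be any connected orbifold.*

*(a) If $\tau(M)<0$, then $M\#k(S^1\times S^3)$ admits an ASD metric for all sufficiently large $k$.*

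*(b) If $N$ is admissible and $\tau(N)\ne0$, then $M\#kN$ admits an ASD metric for all sufficiently large $k$.*

Part (a) is the principal result. Its stabilization preserves the intersection form and the property of being spin. Taubes's theorem is the case of (b) in which $M$ is a manifold and $N=\overline{\mathbb{CP}}{}^2$.

The sign condition in (a) cannot be weakened. Adding $S^1\times S^3$ does not change $\tau$, and an ASD metric forces $\tau\le0$. If $\tau=0$, an ASD metric is conformally flat. No such metric exists on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2\#k(S^1\times S^3)$, because its developing map would immerse a simply connected non-spin open subset into $S^4$.

Part (a) also removes the vanishing hypothesis from Theorem B of [KS1], after stabilization.

**Corollary.** *Let $X$ be the compact orbifold obtained by joining two connected ASD orbifolds along matching cylindrical ends. If at least one of them is not conformally flat, then $X\#k(S^1\times S^3)$ admits an ASD metric for all large $k$.*

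Indeed, as the neck lengthens, the cut-off metrics of [KS1, §3] have $\mathcal E_+\to0$ while $\mathcal E_-$ stays bounded away from zero. Hence $\tau(X)<0$.

One step towards Theorem 2(a) is of independent interest.

**Theorem 3.** *For every connected orbifold $M$, the infimum of $\int|W|^2$ over all $k\geq 0$ and all metrics on $M\#k(S^1\times S^3)$ equals the topological lower bound $48\pi^2|\tau(M)|$.*

### Method

A small neck joining $p$ to $p'$ acts on $W^+$ like a point source at $p$ proportional to $W^-(p')$, together with a similar source at $p'$. We prove a gluing theorem whose constants do not depend on the number of necks (§4). Suitably placed necks cancel the cokernel (§5). A dense array of necks cancels the smoothing error of a parametrix (§6). For Theorem 2(a), this requires $W^+$ to be small compared with $W^-$, which Theorem 3 arranges (§7).

The idea of cancelling curvature and obstructions with small summands comes from [T] and [DF]. The interaction between the two Weyl tensors appears in [GV, MM1]. The use of $W^{2,p}$ sections, $2<p<4$, vanishing at the gluing points follows [KS1]. Solving the glued equation on the unglued pieces is in the spirit of [DK, Ch. 7]. The proofs do not use Taubes's theorem or any earlier gluing theorem.

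## 2. Local constructions

### 2.1 The equation

Fix a background metric $b$. Let $E$ and $F$ be the bundles of trace-free symmetric endomorphisms of $TX$ and of $\Lambda^+$. We give $F$ the norm of 4-tensors. Near a singular point, sections are invariant sections in a uniformizing chart.

For a section $\gamma$ of $E$, put $b_\gamma=b(e^\gamma\cdot,\cdot)$. Let $\mathcal W(\gamma)$ be $W^+(b_\gamma)$, transported to $F$ by the isometry $e^{\gamma/2}$. Then
$$\mathcal W(\gamma)=a_2(\gamma)\nabla^2\gamma+a_1(\gamma)(\nabla\gamma,\nabla\gamma)+a_0(\gamma)\mathrm{Rm}_b,\tag{1}$$
with universal smooth coefficients, and $\mathcal E_+(b_\gamma)=\int|\mathcal W(\gamma)|^2\,d\mathrm{vol}_b$.

Write $D_\sigma$ for the derivative of $\mathcal W$ at $\sigma$. Its symbol is surjective. We use $D_0$ only for the derivative at $0$ with flat background.

Let $J$ be an orientation-preserving map with $J^*b=\omega^2b$. We pull back sections of $E$ as endomorphisms, and sections of $F$ as endomorphisms multiplied by $\omega^2$. Conformal invariance then reads $\mathcal W(J^*\gamma)=J^*\mathcal W(\gamma)$.

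### 2.2 The flat model

Let $\mathbb W=\mathbb W^+\oplus\mathbb W^-$ be the space of algebraic Weyl tensors on $\mathbb R^4$, so that $\mathbb W^+$ is the fibre of $F$. With $r=|x|$, put
$$(q_w)_{ij}=-\tfrac13w_{ikjl}x^kx^l,\qquad \hat q_w=r^{-4}q_w .$$
Then $D_0q_w=w^+$ and $q_w(x)x=0$.

Let $A\in O(4)$ have determinant $-1$, so that $A^*$ interchanges $\mathbb W^+$ and $\mathbb W^-$. For $\lambda>0$, the map $J(x)=\lambda Ax/r^2$ is conformal and preserves orientation. Its derivative is $\lambda r^{-2}A$ composed with reflection in $x^\perp$. Therefore
$$J^*q_w=\lambda^2\hat q_{A^*w}.\tag{2}$$
In particular, $D_0\hat q_v=0$ away from the origin when $v\in\mathbb W^+$.

For constant $u\in\mathbb W^+$, the linearized curvature formula gives
$$\langle u,D_0h\rangle=\partial_kV^k,\qquad V^k=-2u_{ikjl}\,\partial_lh_{ij}.$$

**Lemma 4.** *For $h=\hat q_v$ with $v\in\mathbb W$, the outward flux of $V$ through any sphere centred at $0$ is $c_0\langle u,v\rangle$, where $c_0=\pi^2/6$.*

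*Proof.* The Bianchi identity gives $u_{ikjl}v_{iljk}=\frac12\langle u,v\rangle$. Using the fourth moments of $S^3$, we find
$$\int_{S^3}\langle q_u,q_v\rangle=\frac19\cdot\frac{2\pi^2}{24}\cdot\frac32\langle u,v\rangle=\frac{\pi^2}{72}\langle u,v\rangle.$$
For $h=q_v$, the flux at radius $r$ is $\frac{\pi^2}2r^4\langle u,v\rangle$ by the divergence theorem. For $h=\phi(r)q_v$ it is therefore
$$\frac{\pi^2}2r^4\phi\,\langle u,v\rangle+6r^5\phi'\int_{S^3}\langle q_u,q_v\rangle=\frac{\pi^2}2\Big(r^4\phi+\frac{r^5\phi'}6\Big)\langle u,v\rangle.$$
Take $\phi=r^{-4}$. ∎

**Lemma 5.** *There is a set $\mathcal A\subset O(4)\setminus SO(4)$ with $L=7200$ elements such that, for $u\in\mathbb W^+$ and $w,w'\in\mathbb W^-$, with sums over $A\in\mathcal A$,*
$$\sum A^*w'=\sum(A^{-1})^*w=\sum\langle u,A^*w'\rangle(A^{-1})^*w=0,$$
$$\sum\langle u,A^*w'\rangle A^*w'=\frac L5|w'|^2u.$$

*Proof.* Let $I\subset SO(3)$ be the icosahedral group. It acts absolutely irreducibly on trace-free symmetric $3\times3$ matrices. Let $\tilde I\subset SO(4)$ be the preimage of $I\times I\subset SO(\Lambda^+)\times SO(\Lambda^-)$. Fix a reflection $A_0$ and put $\mathcal A=A_0\tilde I$.

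Then $A^*w'$ depends only on the first factor of $I\times I$, and $(A^{-1})^*w$ only on the second. The first three sums vanish because there are no invariant vectors. The last identity is Schur orthogonality. ∎

### 2.3 Flat backgrounds

Let $g$ be a metric, and fix an oriented orthonormal frame at a point $p$. Rescale $g$ by the exponential of the quadratic polynomial in normal coordinates that makes the Ricci tensor vanish at $p$. In normal coordinates for the new metric,
$$g=e^{2\psi}e^{\gamma_p},\qquad \psi=O(r^2),\qquad \operatorname{tr}\gamma_p=0,\qquad\gamma_p=q_{W(p)}+O(r^3).$$
This construction is equivariant under the local group $\Gamma_p$. In a uniformizing chart it depends smoothly on the point and the frame.

Let $P$ be a finite set of framed points whose coordinate balls $B_{4\kappa}/\Gamma_p$ are embedded and disjoint. Let $\eta$ be a radial cutoff equal to $1$ on $B_{3\kappa}$ and supported in $B_{4\kappa}$. Near $p\in P$ put
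$$b=e^{2(1-\eta)\psi}e^{(1-\eta)\gamma_p},\qquad\gamma=\eta\gamma_p,$$
and elsewhere put $b=g$ and $\gamma=0$. Then $b_\gamma$ is conformal to $g$, and $b$ is Euclidean on $U_p=B_{3\kappa}/\Gamma_p$. We call $(b,\gamma)$ the *flattening* of $g$ at $P$.

Now apply this to $\varepsilon^{-2}g$, with $g$ and $\kappa$ fixed and $\varepsilon\to0$. The function $\gamma_p(x)$ is replaced by $\gamma_p(\varepsilon x)=\varepsilon^2q_{W(p)}+O(\varepsilon^3)$, and $\psi(x)$ by $\psi(\varepsilon x)$. Thus, in the rescaled metric, $b-\varepsilon^{-2}g$ and $\gamma$ are $O(\varepsilon^2)$ in every $C^m$, uniformly in $P$. Moreover,
$$\|\gamma\|_{C^3}\le C(\kappa)\varepsilon^2\big(\sup|W|_g+O(\varepsilon)\big),\qquad
\|\mathcal W(\gamma)\|_{C^1}\le\varepsilon^2\big(\sup|W^+|_g+O(\varepsilon)\big).\tag{3}$$

### 2.4 Necks

Let $X$ be a possibly disconnected orbifold, with $b$ Euclidean on disjoint balls $U_p=B_{3\kappa}/\Gamma_p$, $p\in P$. Suppose $P$ is divided into pairs $\{p,p'\}$. Suppose we are given $A_p\in O(4)\setminus SO(4)$ with $A_{p'}=A_p^{-1}$ and $A_p\Gamma_pA_p^{-1}=\Gamma_{p'}$.

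Given $0<\lambda_p=\lambda_{p'}\le\kappa^2/4$, delete the balls $\{r\le\lambda_p/(3\kappa)\}$. Identify the remaining annuli in $U_p$ and $U_{p'}$ by
$$J_p(x)=\lambda_pA_px/r^2.$$
The resulting orbifold $Y$ inherits an orientation, the conformal class of $b$, the bundles $E,F$ and the map $\mathcal W$. Its diffeomorphism type does not depend on the $\lambda_p$.

A neck between different components forms their connected sum. A neck within a component adds a summand $S^1\times S^3$. Since the necks are conformally flat, $\tau(Y)=\tau(X)$.

Let $\zeta$ be a radial cutoff equal to $1$ on $B_\kappa$ and supported in $B_{2\kappa}$. A section $u$ of $E$ or $F$ over $X$ determines a section $[u]$ over $Y$. It equals $u$ off the necks, and on a neck
$$[u]=(\zeta\circ J_p)\,u+\zeta\,J_p^*u .$$

## 3. Regularity

**Lemma 6.** *If an orbifold has a $W^{2,3}$ metric $g$ with $W^+=0$ almost everywhere, then it has a smooth ASD metric.*

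*Proof.* Recall that $W^{2,3}\subset W^{1,12}\subset C^{0,2/3}$. Work in a uniformizing chart centred at an arbitrary point. After a linear change and a dilation, $g$ is as close as we like to the Euclidean metric in $W^{2,3}(B_1)$.

By perturbation of the Euclidean Dirichlet problem, there is $u\in W^{2,3}$ close to $1$, with boundary value $1$, such that $\hat g=u^2g$ is scalar-flat. In the same way we obtain $\hat g$-harmonic functions with boundary values $x^i$, close to $x^i$ in $W^{3,3}\subset C^1$. These form new coordinates. By uniqueness, both constructions are equivariant.

In the new coordinates $\hat g$ is $W^{2,3}$ and satisfies
$$W^+=0,\qquad \mathrm{Scal}=0,\qquad\partial_l(\hat g^{ij}\Gamma^m_{ij})=0.$$
This system has the form $a(\hat g)\partial^2\hat g=a'(\hat g)(\partial\hat g,\partial\hat g)$. Its symbol is injective. To see this, take a unit covector $e_0$ and a symmetric tensor $h$ in the kernel. The symbol of the $\Lambda^+\otimes\Lambda^+$ block of the curvature is a nonzero multiple of $(h_{ij})_{1\le i,j\le3}$, so these entries vanish. The last equation gives $h_{0j}=\frac12\delta_{0j}\operatorname{tr}h$, so $h=0$.

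The right side of the system is in $L^6$. Interior regularity for systems with injective symbol gives successively $\hat g\in W^{2,6}$, $\hat g\in C^{2,1/3}$ and $\hat g\in C^\infty$.

A transition map between two such charts pulls one smooth scalar-flat metric back to $v^2$ times another. Hence $v$ is harmonic, and so smooth. The components of the transition map are then harmonic for a smooth metric, so they are smooth too.

We obtain a smooth orbifold atlas, $C^1$-compatible with the original one, in which the conformal class is smooth. The two smooth structures are diffeomorphic: make the identity map linear in charts near each singular point by a radial cutoff, and smooth it elsewhere by Whitney approximation. ∎

## 4. A gluing theorem uniform in the number of necks

Take $X,b,P,A_p$ as in §2.4, with $\kappa\le1/10$. Let $\gamma$ be a smooth section of $E$, and write $D=D_\gamma$. We use the uniformly local norms
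$$\|f\|_t=\sup_{x\in X}\|f\|_{L^t(B(x,1))},\qquad\|h\|=\|h\|_\infty+\|\nabla h\|_6+\|\nabla^2h\|_3.$$
The second is a norm on $W^{2,3}$. Consider the following conditions, where $\Lambda\ge1$ and $\mu,\theta\in(0,1]$.

**(H1)** We have $|\mathrm{Rm}_b|\le\Lambda$ and $|\Gamma_p|\le\Lambda$. Each unit ball has volume at most $\Lambda$ and meets at most $\Lambda$ of the $U_p$.

**(H2)** We have $\|\gamma\|_{C^3}\le\Lambda\mu$, and $\gamma=q_{w_p}+O(r^3)$ on $U_p$ for some $w_p\in\mathbb W$.

**(H3)** There are linear operators $G:L^3\to W^{2,3}$ and $\Pi:L^1\to L^3$ with
$$DG=1-\Pi,\qquad\|Gf\|\le\Lambda\|f\|_3,\qquad\|\Pi f\|_3\le\Lambda\|f\|_1.$$

Put $v_p=A_p^*(w_{p'}^-)\in\mathbb W^+$. Define the *source* $S_p=D(\zeta\hat q_{v_p})$ pointwise on $U_p\setminus\{p\}$, and extend it by zero. Since $D_0\hat q_{v_p}=0$ and $\gamma$ vanishes to second order at $p$, we have $|S_p|\le C\mu r^{-2}$. So $S_p\in L^1$.

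Let $\varphi$ be a $C^2$ section of $F$. Integrate by parts over $\{r>r_0\}$ and let $r_0\to0$. The only surviving boundary term is the flux of Lemma 4, with $u=\varphi(p)$. Thus
$$\int\langle S_p,\varphi\rangle=-\frac{c_0}{|\Gamma_p|}\langle v_p,\varphi(p)\rangle+\int\langle\zeta\hat q_{v_p},D^*\varphi\rangle.\tag{4}$$

A *scale vector* is a family $s=(s_p)$ with $s_p=s_{p'}\in(0,1]$. Write $S(s)=\sum_ps_pS_p$. The last condition says that the sources can cancel the error $\Pi$.

**(H4)** There is a weakly continuous map $f\mapsto s(f)$ from $\mathcal B=\{f\in L^3(F):\|f\|_3\le\theta\mu\}$ to scale vectors such that
$$\|\Pi(f-S(s(f)))\|_3\le\theta\mu/2.$$

**Proposition 7.** *There is $\lambda=\lambda(\kappa,\Lambda,\theta)\in(0,1)$ with the following property. If (H1)–(H4) hold and*
$$\|\mathcal W(\gamma)\|_{C^1}\le\lambda^3\mu,\tag{5}$$
*then $Y$ admits a smooth ASD metric.*

*Proof.* Constants $C$ depend only on $\kappa$ and $\Lambda$, and $\lambda$ is small. For a scale vector $s$, form $Y$ with $\lambda_p=\lambda\sqrt{s_p}$. All estimates will be uniform in $s$.

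**Step 1: an equation on $X$.** Let $X'$ be $X$ with the balls $\{r<\sqrt{\lambda_p}/2\}$ removed. On $X'$ we have $[u]=u+Tu$, where $Tu=\zeta J_p^*u$ on $U_p$ and $Tu=0$ elsewhere.

Choose a function $\chi:X\to[0,1]$ which vanishes off $X'$, equals $1$ outside the balls $\{r<2\sqrt{\lambda_p}\}$, and satisfies $\chi+\chi\circ J_p=1$ on the necks. On $U_p$ we take it to be a fixed smooth function of $r/\sqrt{\lambda_p}$. If $Z$ is a section over $Y$, then $\chi Z$ is a section over $X$, and $[\chi Z]=Z$.

For $h\in W^{2,3}(X,E)$ put
$$Z(h)=\mathcal W([\gamma+h])-[Dh].$$
It suffices to find $s$ and $h$ with
$$Dh+\chi Z(h)=0\quad\text{on }X.\tag{6}$$
Indeed, applying $[\,\cdot\,]$ to (6) gives $\mathcal W([\gamma+h])=0$, and Lemma 6 applies.

On $U_p$ write $|u|_*=r^{-2}|u|+r^{-1}|\partial u|+|\partial^2u|$. If $r^2|\sigma|_*$ and $r^2|\sigma'|_*$ are bounded, then (1) gives
$$|(D_\sigma-D_{\sigma'})u|\le Cr^2|\sigma-\sigma'|_*|u|_*.\tag{7}$$
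On $X'\cap U_p$ we have $\lambda_p\le4r^2$, and for sections of $E$,
$$|Tu|_*\le C\lambda_p^2r^{-4}\,|u|_*\circ J_p,\qquad|\gamma|_*\le C\mu,\qquad|T\gamma|_*\le C\mu\lambda_p^2r^{-4}\le C\mu.\tag{8}$$

**Step 2: the initial error.** We claim that
$$\|\chi Z(0)\|_3\le C\mu\lambda^{5/3},\qquad\|\chi Z(0)-\lambda^2S(s)\|_1\le C\mu\lambda^{5/2}.\tag{9}$$
Outside the $U_p$ we have $Z(0)=\mathcal W(\gamma)$, which is controlled by (5). On $X'\cap U_p$,
$$Z(0)=\mathcal W(\gamma)+\mathcal W(T\gamma)+\int_0^1(D_{\gamma+tT\gamma}-D_{tT\gamma})T\gamma\,dt.$$
For $r\le\kappa$ we have $\mathcal W(T\gamma)=J_p^*\mathcal W(\gamma)=O(\mu\lambda^3)$. For $r\ge\kappa$ this term is $O(\mu\lambda_p^2)$. With (7) and (8) we get
$$|Z(0)|\le C\mu(\lambda^3+\lambda_p^2r^{-2}).$$
Integration over $r\ge\sqrt{\lambda_p}/2$ proves the first estimate in (9). It also follows that $\chi Z(0)$ and $\lambda_p^2S_p$ both have $L^1$ norm $O(\mu\lambda^3)$ on $\{r\le2\sqrt{\lambda_p}\}$.

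On $\{r\ge2\sqrt{\lambda_p}\}$ we have $\chi=1$. By (2), $\lambda_p^2S_p=DTq$, where $q=q_{w_{p'}^-}$. Since $w_{p'}^+=\mathcal W(\gamma)(p')$, conditions (H2) and (5) give $|\gamma-q|_*\le C\mu(r+\lambda^3)$ on $U_{p'}$. Hence
$$|Z(0)-\lambda_p^2S_p|\le|\mathcal W(\gamma)|+|DT(\gamma-q)|+Cr^2|T\gamma|_*^2\le C\mu(\lambda^3+\lambda_p^3r^{-5}).$$
The integral of the right side over this region is $O(\mu\lambda^{5/2})$. This proves (9).

**Step 3: dependence on $h$.** Suppose that $\|h\|\le1$ and that $h$ vanishes on $P$. We claim that
$$\|\chi(Z(h)-Z(0))\|_3\le C(\lambda^{2/3}\|h\|+\|h\|^2).\tag{10}$$
Since $h(p)=0$ and $2<3<4$, the Morrey and Hardy inequalities give
$$|h|\le Cr^{2/3}\|h\|\ \text{ on }U_p,\qquad\big\||h|_*\big\|_{L^3(U_p)}\le C\|h\|.\tag{11}$$
In particular, $r^{-1}|h|+|\partial h|$ has $L^6(U_p)$ norm at most $C\|h\|$. The Jacobian of $J_p$ is $(\lambda_p/r^2)^4$, and $\lambda_p/r^2\le4$ on $X'$. Changing variables therefore gives $\|Th\|\le C\|h\|$ on $X'$.

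By (8), $[\gamma]$ is bounded in $C^2(X')$. So (1) shows that
$$Q=\mathcal W([\gamma]+[h])-\mathcal W([\gamma])-D_{[\gamma]}[h]$$
satisfies $\|\chi Q\|_3\le C\|h\|^2$.

Outside the $U_p$ we have $Z(h)-Z(0)=Q$. On $X'\cap U_p$,
$$\begin{aligned}Z(h)-Z(0)-Q={}&(D_{[\gamma]}-D)h+(D_{[\gamma]}-D_0)Th\\&+(D_0T-TD_0)h+T(D_0-D)h.\end{aligned}$$
The first term is bounded by $C\lambda_p^2r^{-2}|h|_*\le C\lambda|h|_*$.

Each of the other three is bounded by $C\lambda_p^2r^{-2}\,|h|_*\circ J_p$. For the second and fourth, use (7), (8) and $|J_px|\le4r$. For the third, $D_0$ commutes with $J_p^*$, so only derivatives of $\zeta$ contribute, and these are supported in $r\ge\kappa$. Finally, changing variables gives
$$\int_{X'\cap U_p}\big(\lambda_p^2r^{-2}\,|h|_*\circ J_p\big)^3\le\lambda_p^2\int_{U_{p'}}|h|_*^3.$$
Together with (11), this proves (10).

**Step 4: making $Gf$ vanish on $P$.** Let $\Theta$ be a $\Gamma_p$-invariant trace-free symmetric matrix. Pull back the conformal class of $b_\gamma$ by the flow of the vector field $\frac12\zeta\,\Theta x$. Write the result as the class of $b_{\gamma_t}$, and put $\ell_p(\Theta)=\frac{d}{dt}\gamma_t|_{t=0}$.

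This section is supported in $U_p$, equals $\Theta$ at $p$, and has $C^2$ norm at most $C|\Theta|$. By naturality of $W^+$,
$$|D\ell_p(\Theta)|\le C|\Theta|\,\|\mathcal W(\gamma)\|_{C^1}\le C\lambda^3|\Theta|.$$
Put $G'f=Gf-\sum_p\ell_p((Gf)(p))$. Then $G'f$ vanishes on $P$, and
$$\|G'f\|\le C\|f\|_3,\qquad DG'=1-\Pi-K,\qquad\|Kf\|_3\le C\lambda^3\|f\|_3.$$

**Step 5: the fixed point.** For $f\in\mathcal B$, take
$$s=s(f),\qquad h=G'(\lambda^2f-\chi Z(0)).$$
By (9), $\|h\|\le C\mu\lambda^{5/3}$. Equation (6) becomes $f=\Phi(f)$, where
$$\Phi(f)=\Pi(f-S(s))+\lambda^{-2}\mathcal R,$$
$$\mathcal R=\Pi(\lambda^2S(s)-\chi Z(0))+K(\lambda^2f-\chi Z(0))-\chi(Z(h)-Z(0)).$$
By (9) and (10), $\|\mathcal R\|_3\le C\mu\lambda^{7/3}$. Thus
$$\|\Phi(f)\|_3\le\theta\mu/2+C\mu\lambda^{1/3}.$$
If $\lambda$ is small in terms of $\kappa,\Lambda,\theta$, then $\Phi$ maps $\mathcal B$ to itself.

The set $\mathcal B$ is convex, and it is compact and metrizable in the weak topology of $L^3$. We check that $\Phi$ is weakly continuous. Let $f_n\rightharpoonup f$. Then $s(f_n)\to s(f)$, whose entries are positive. So the corresponding sections $\chi Z(0)$ converge in $L^3$, and the sources converge in $L^1$.

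It follows that $h_n\rightharpoonup h$ in $W^{2,3}$, and hence strongly in $C^0\cap W^{1,6}$. The same holds for $Th_n$ near the support of $\chi$. Since (1) is affine in the second derivatives, $\Phi(f_n)\rightharpoonup\Phi(f)$. The Schauder–Tychonoff theorem now gives a fixed point. ∎

## 5. Proof of Theorem 1

Suppose first that $N=S^1\times S^3$ and both $X_i$ are conformally flat. Choose conformal metrics that are flat near the gluing points. This is possible at a singular point because a finite group of Möbius transformations fixing a point is linearizable. Then §2.4 gives a conformally flat metric on the sum. We exclude this case from now on.

Let $\mathcal H$ be the kernel of the adjoint of the linearization of $W^+$ on $X_1\sqcup X_2$, so that $\dim\mathcal H=d$. Consider all possible necks $\nu=(p,p',A)$ between distinct framed smooth points, with $p\in X_1\sqcup X_2$. If $N=S^1\times S^3$, take $p'\in X_1\sqcup X_2$. Otherwise take $p'\in N$, and extend elements of $\mathcal H$ by zero over $N$. In either case some choice of $p'$ has $W^-(p')\ne0$. Define $\omega_\nu\in\mathcal H^*$ by
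$$\omega_\nu(\varphi)=\langle\varphi(p),A^*W^-(p')\rangle+\langle\varphi(p'),(A^{-1})^*W^-(p)\rangle.$$

*The $\omega_\nu$ positively span $\mathcal H^*$.* If not, some $\varphi\ne0$ has $\omega_\nu(\varphi)\ge0$ for all $\nu$. For fixed $p,p'$, the sum of these numbers over $A\in\mathcal A$ is zero by Lemma 5, so each is zero. Multiply them by $\langle\varphi(p),A^*W^-(p')\rangle$ and sum again. Lemma 5 gives
$$|\varphi(p)|^2\,|W^-(p')|^2=0.$$
Choosing $p'$ with $W^-(p')\neq0$ and varying $p$ gives $\varphi=0$, a contradiction.

By Steinitz's theorem, a set that positively spans $\mathbb R^d$ has a subset of at most $2d$ elements that also does (see [Da]). Choose such a set of necks and enlarge it arbitrarily to $k$ necks. Positive spanning is an open condition, so we may assume that their endpoints are distinct and different from $x_1,x_2$. If $N\neq S^1\times S^3$, use a separate copy of $N$ for each neck. Finally add the given neck joining $x_1$ to $x_2$.

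Let $X$ be the disjoint union of all the pieces, and flatten its metric at the endpoints, with $\kappa$ small. Then $\mathcal W(\gamma)=0$. Consequently $D$ differs from the original linearization by bundle isomorphisms, and these are the identity on $P$. We may therefore identify $\ker D^*$ with $\mathcal H$ without changing values on $P$.

Let $\Pi$ be the orthogonal projection onto $\ker D^*$, and put $G=D^*(DD^*)^{-1}(1-\Pi)$. As $DD^*$ is elliptic, (H1)–(H3) hold with $\mu=1$ and some $\Lambda$.

By (4), for each of the $k$ chosen necks, $\Pi(S_p+S_{p'})$ represents $-c_0\omega_\nu$. So the $k+1$ vectors $\Pi(S_p+S_{p'})$ positively span $\ker D^*$. In particular, the linear map $s\mapsto\Pi S(s)$ has a right inverse $\Sigma$.

This map also has a kernel vector $t$ with all entries positive. To find one, write the negative of each of the $k+1$ vectors as a nonnegative combination of them, and add the resulting relations. Rescale $t$ so that its entries are at most $1/2$.

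For small $\theta$ and $f\in\mathcal B$, the vector $s(f)=t+\Sigma\Pi f$ is a scale vector. It depends weakly continuously on $f$ and satisfies $\Pi(f-S(s(f)))=0$. Thus (H4) holds, and Proposition 7 proves the theorem. ∎

## 6. Dense arrays of necks

We prove Theorem 2(b) together with the following statement.

**Proposition 8.** *There is $\delta\in(0,1)$, depending only on the local groups of the connected orbifold $M$, with the following property. Suppose $M$ has a metric $g$ with $|W|\le1$ and $|W^+|\le\delta$, such that $\Omega=\{|W^-|\ge1/2\}$ has at least half the total volume. Then $M\#k(S^1\times S^3)$ admits an ASD metric for all large $k$.*

Call this case (a), and call Theorem 2(b) case (b). In case (b), choose any metric $g$ on $M$ with $|W|\le1$ and put $\Omega=M$. Also scale the ASD metric on $N$ so that $|W^-(y)|=1$ at some framed point $y$.

We work with the metric $\varepsilon^{-2}g$ on $M$, and denote its volume by $V$. Put
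$$\mu=\varepsilon^2\ \text{ in case (a)},\qquad\mu=1\ \text{ in case (b)}.$$
We will choose a mesh size $\rho$, then $\kappa$, then $\delta$. The number $\varepsilon$ is taken small last, depending on all of these and on $g$. In this section, constants $C,C_i$ depend only on the local groups of $M$.

**Step 1: a parametrix.** Let $(b,\gamma)$ be any flattening of $\varepsilon^{-2}g$. For small $\varepsilon$, cover $M$ by uniformizing charts of diameter less than $1$ and size bounded below, with bounded multiplicity. Choose a subordinate partition of unity $\phi_j$, and cutoffs $\psi_j$ equal to $1$ on a fixed-size neighbourhood of $\operatorname{supp}\phi_j$. All the bounds, including those on derivatives of these functions, can be taken to depend only on the local groups.

By §2.3, the coefficients of $D$ in these charts converge to those of $D_0$ in every $C^m$ as $\varepsilon\to0$, uniformly in $P$. The usual symbolic construction [Ta], stopped after finitely many terms, gives in each chart an operator $R_j$ of order $-4$ such that $1-DD^*R_j$ has a $C^2$ kernel. Average $R_j$ over the local group, and put
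$$G=\sum_j\psi_jD^*R_j\phi_j,\qquad\Pi=1-DG.$$
By the $L^3$ boundedness of operators of order zero and Sobolev embedding, $\|Gf\|\le C\|f\|_3$. By pseudolocality, the kernel of $\Pi$ is bounded in $C^2$. It is supported within distance $1$ of the diagonal. Hence
$$\|\Pi f\|_3\le C_0\sup_\varphi\Big|\int\langle f,\varphi\rangle\Big|\le C_0\|f\|_1,\tag{12}$$
where $\varphi$ ranges over sections supported in a unit ball with $\|\varphi\|_{C^2}\le1$.

These estimates involve only finitely many derivatives of the coefficients. So, once $\varepsilon$ is small, **the constant $C_0$ is independent of $\kappa$, $P$ and $g$**.

In case (b), on each copy of $N$, flattened at $y$, take $\Pi=0$ and let $G$ be a fixed right inverse of $D$. This exists because $H^2(N)=0$.

**Step 2: placing the necks.** Let $\rho$ be small, and let $M_\rho$ be the set of points at distance at least $C_1\rho$ from the singular set. Here $C_1$ is chosen so that balls of radius $2\rho$ centred in $M_\rho$ are smooth embedded balls.

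Choose a maximal $\rho$-separated set $z_1,\dots,z_n$ in $M_\rho$, and partition $M_\rho$ into measurable cells $\mathcal C_i\subset B(z_i,\rho)$. Comparing volumes gives $n\le C_2\rho^{-4}V$.

Given $k$, define $\varepsilon$ by $k=LC_2\rho^{-4}V$. Then $Ln\le k$, and $\varepsilon\to0$ as $k\to\infty$.

Let $\rho'$ be a sufficiently small fixed multiple of $\rho$. For small $\varepsilon$, the set $(\Omega\cap M_\rho)\setminus\bigcup_iB(z_i,\rho')$ has volume at least $V/4$. A maximal $\rho'$-separated subset of it has at least $C^{-1}\rho'^{-4}V\ge n+2k$ points. Call these the *spare sites*.

Let $\kappa\le\rho'/(100L)$. In case (b), also take $\kappa$ small enough to flatten $N$ at $y$. Along a geodesic starting at $z_i$, place $L$ points $p_{i,A}$, $A\in\mathcal A$, spaced $12\kappa$ apart and with parallel frames. Join $p_{i,A}$ by a neck with matrix $A$ to a point $p'_{i,A}$, chosen as follows.

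- In case (a), assign to each $i$ its own spare site $z_i'$, and place the points $p'_{i,A}$ near $z'_i$ in the same way.
- In case (b), let $p'_{i,A}$ be the point $y$ in a new copy of $N$.

Add $k-Ln$ *extra necks* with arbitrary matrices. In case (a) they join pairs of unused spare sites. In case (b) they join unused spare sites to $y$ in new copies of $N$.

The glued orbifold is $M\#k(S^1\times S^3)$ in case (a) and $M\#kN$ in case (b). Each ball of radius $2$ contains at most $C(\rho)$ endpoints. Flatten the metric at all the endpoints.

Put $w_i=\varepsilon^2W^-_g(z_i)$. Put $w_i'=\varepsilon^2W_g^-(z_i')$ in case (a) and $w'_i=W^-(y)$ in case (b). Then $|w_i|\le\mu$ and $\mu/2\le|w_i'|\le\mu$. The tensors $v_p$ of §4 satisfy $|v_p|\le\mu$ and
$$v_{p_{i,A}}=A^*w'_i+O(\varepsilon\mu),\qquad v_{p'_{i,A}}=(A^{-1})^*w_i+O(\varepsilon\mu).\tag{13}$$

**Step 3: choosing the scales.** Take $\theta=1$, and let $\|f\|_3\le\mu$. Using radial parallel transport to $z_i$, put $f_i=\int_{\mathcal C_i}f\in\mathbb W^+$. Then $|f_i|\le\mu$. Give the extra necks the scale $s=\kappa$, and give the neck $(i,A)$ the scale
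$$s_{i,A}(f)=\frac12-\frac{5\langle f_i,A^*w_i'\rangle}{c_0L|w'_i|^2}\in\Big[\frac14,\frac34\Big].$$
This is weakly continuous in $f$. By Lemma 5,
$$-c_0\sum_As_{i,A}A^*w_i'=f_i,\qquad\sum_As_{i,A}(A^{-1})^*w_i=0.\tag{14}$$
So, to leading order, the sources near $z_i$ add up to $f_i$, and those at the other ends of the same necks cancel.

Let $\varphi$ be a test section on $M$ as in (12). It varies by $O(\rho)$ on each cell, and the part of its support outside $M_\rho$ has volume $O(\rho^4)$. Hence
$$\Big|\int\langle f,\varphi\rangle-\sum_i\langle f_i,\varphi(z_i)\rangle\Big|\le C\rho\mu.$$

Next, the last term in (4) is at most $C\kappa^2\mu$, because $|\hat q_{v_p}|\le C\mu r^{-2}$. The section $\varphi$ varies by $O(\kappa)$ on each cluster of $L$ points. Each endpoint of an extra neck contributes $O(\kappa\mu)$. So (4), (13) and (14) give
$$\Big|\int\langle S(s(f)),\varphi\rangle-\sum_i\langle f_i,\varphi(z_i)\rangle\Big|\le C(\rho)\big(\kappa+O(\varepsilon)\big)\mu.$$
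By (12),
$$\|\Pi(f-S(s(f)))\|_3\le C_0\big(C\rho+C(\rho)\kappa+O(\varepsilon)\big)\mu.$$
Fix $\rho$ with $C_0C\rho\le1/6$, and then $\kappa$ with $C_0C(\rho)\kappa\le1/6$. Then (H4) holds for all small $\varepsilon$.

**Step 4: conclusion.** By (3) and Steps 1 and 2, conditions (H1)–(H3) hold for all small $\varepsilon$. The constant $\Lambda$ depends only on $\rho$, $\kappa$, the local groups and, in case (b), the metric on $N$ and the point $y$. Let $\lambda=\lambda(\kappa,\Lambda,1)$ be given by Proposition 7.

In case (a), put $\delta=\lambda^3/2$. This depends only on the local groups. By (3), for small $\varepsilon$,
$$\|\mathcal W(\gamma)\|_{C^1}\le\varepsilon^2(\delta+O(\varepsilon))\le\lambda^3\mu.$$
In case (b), $\mathcal W(\gamma)$ is $O(\varepsilon^2)$ in $C^1$ on $M$ and vanishes on the copies of $N$, while $\mu=1$.

In both cases (5) holds for all large $k$, so Proposition 7 applies. This proves Proposition 8 and Theorem 2(b). ∎

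## 7. Reducing the Weyl energy

### Proof of Theorem 3

Reversing orientation if necessary, assume $\tau(M)\le0$. Let $m$ be the infimum of $\mathcal E_+$ over all $k$ and all metrics on $M\#k(S^1\times S^3)$. We must show that $m=0$.

Suppose $m>0$, and take any such metric $g$ with $\mathcal E_+(g)\le2m$. We will add necks that lower $\mathcal E_+$ by a positive amount depending only on $m$ and $\tau(M)$. This contradicts the definition of $m$.

**Choosing the points.** We have $m\le\mathcal E_+\le\mathcal E_-$ and
$$\mathcal E_++\mathcal E_-\le\mathcal E_0:=4m+48\pi^2|\tau(M)|.$$
Define $\alpha>0$ by $\alpha^2=m/(2\mathcal E_0)$. The open sets $\Omega_\pm=\{|W^\pm|>\alpha|W|\}$ satisfy
$$\int_{\Omega_\pm}|W|^2\ge\mathcal E_\pm-\alpha^2\mathcal E_0\ge m/2.$$
The measure $|W|^2d\mathrm{vol}$ has no atoms. So there are disjoint compact sets $K_\pm\subset\Omega_\pm$ of smooth points, each of measure at least $m/8$.

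Change $g$ conformally so that $|W|=1$ on $K_+\cup K_-$. Each $K_\pm$ then has volume at least $m/8$. For small $\varepsilon$ we can therefore choose $n\ge c_1m\varepsilon^{-4}$ points in each of $K_+$ and $K_-$, all mutually $10\varepsilon$-separated, where $c_1>0$ is universal. Pair the points $p\in K_+$ with the points $p'\in K_-$.

Flatten $\varepsilon^{-2}g$ at these points with $\kappa=1$. Join each pair by a neck as in §2.4, with a small parameter $\lambda$ independent of $\varepsilon$ and a matrix $A\in\mathcal A$ depending on the pair. Use the conformal structure defined by $[\gamma]$. It is smooth, and it agrees with the old one off the necks.

**The effect of one neck.** Write $w=W_g(p)$ and $w'=W_g(p')$. Let $q$ be the section equal to $q_w$ on $U_p$ and to $q_{w'}$ on $U_{p'}$. On these balls $\gamma=\varepsilon^2q+O(\varepsilon^3)$ in $C^2$. So the neck changes $\mathcal E_+$ by $\varepsilon^4(\Delta+O(\varepsilon))$, uniformly over the pairs, where
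$$\Delta=\int_{\rm neck}|D_0[q]|^2-|B_3|\,(|w^+|^2+|w'^+|^2).$$

On the half $\sqrt\lambda\le r\le3$ of the neck next to $p$, equation (2) gives
$$D_0[q]=w^++\lambda^2D_0(\zeta\hat q_{A^*w'}).$$
By Lemma 4, the integral of $D_0(\zeta\hat q_{A^*w'})$ over this half is $-c_0A^*(w'^-)$.

For $\sqrt\lambda\le r\le1$, the second term in $D_0[q]$ equals $J_p^*(w'^+)$. By conformal invariance, its squared $L^2$ norm there is $(\lambda^2-\lambda^4)|B_1||w'^+|^2$. For $r\ge1$ it is $O(\lambda^2)$. The integral of $|D_0[q]|^2$ over this half is therefore
$$(|B_3|-\lambda^2|B_1|)\,|w^+|^2-2c_0\lambda^2\langle w^+,A^*(w'^-)\rangle+\lambda^2|B_1||w'^+|^2+O(\lambda^4).$$
Adding the corresponding expression for the other half gives
$$\Delta=-2c_0\lambda^2\,\mathcal I(A)+O(\lambda^4),\qquad \mathcal I(A)=\langle w^+,A^*(w'^-)\rangle+\langle w'^+,(A^{-1})^*(w^-)\rangle.$$
Since $|w|=|w'|=1$, the constant in $O(\lambda^4)$ is universal, and $|\mathcal I|\le1$.

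By Lemma 5, $\mathcal I$ has mean zero on $\mathcal A$, and its mean square is at least $|w^+|^2|w'^-|^2/5\ge\alpha^4/5$. Thus
$$\max_{\mathcal A}\mathcal I\ \ge\ \tfrac12\operatorname{mean}|\mathcal I|\ \ge\ \tfrac12\operatorname{mean}\mathcal I^2\ \ge\ \alpha^4/10.$$
Choose a maximizing $A$ for each pair, and choose $\lambda$ small depending only on $\alpha$. Then $\Delta\le-\beta$ for some $\beta=\beta(\alpha)>0$.

For small $\varepsilon$, the $n$ necks together lower $\mathcal E_+$ by at least $c_1m\beta/2$. This amount is independent of $g$, which gives the contradiction. ∎

### Proof of Theorem 2(a)

Let $\delta$ be as in Proposition 8. Adding copies of $S^1\times S^3$ changes neither $\tau$ nor the local groups, and hence does not change $\delta$. Every metric on such a sum has $\mathcal E_-\ge48\pi^2|\tau(M)|>0$.

By Theorem 3, some $M'=M\#j(S^1\times S^3)$ has a metric $g_0$ with $\delta^{-2}\mathcal E_+\le\mathcal E_-/8$. Choose $t>0$ with $t\operatorname{vol}(g_0)\le\mathcal E_-/8$, and put
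$$g=\big(|W^-|_{g_0}^2+\delta^{-2}|W^+|_{g_0}^2+t\big)^{1/2}\,g_0.$$
This smooth metric satisfies $|W|\le1$, $|W^+|\le\delta$ and $\operatorname{vol}(g)\le\frac54\mathcal E_-$. For $\Omega=\{|W^-|_g\ge1/2\}$ we get
$$\tfrac45\operatorname{vol}(g)\le\mathcal E_-\le\operatorname{vol}(\Omega)+\tfrac14\operatorname{vol}(g).$$
So $\Omega$ has more than half the volume. Proposition 8 applies to $(M',g)$ and proves the theorem. ∎

## References

[AV] A. Ache and J. Viaclovsky, *Asymptotics of the self-dual deformation complex*, J. Geom. Anal. 25 (2015); arXiv:1201.1028.

[Da] C. Davis, *Theory of positive linear dependence*, Amer. J. Math. 76 (1954), 733–746.

[DF] S. Donaldson and R. Friedman, *Connected sums of self-dual manifolds and deformations of singular spaces*, Nonlinearity 2 (1989), 197–239.

[DK] S. Donaldson and P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

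[F] A. Floer, *Self-dual conformal structures on $l\mathbb{CP}^2$*, J. Differential Geom. 33 (1991), 551–573.

[GV] M. Gursky and J. Viaclovsky, *Critical metrics on connected sums of Einstein four-manifolds*, Adv. Math. 292 (2016).

[KS1] A. Kovalev and M. Singer, *Gluing theorems for anti-self-dual metrics*, arXiv:math/9802055.

[KS2] A. Kovalev and M. Singer, *Gluing theorems for complete anti-self-dual spaces*, Geom. Funct. Anal. 11 (2001); arXiv:math/0009158.

[LS] C. LeBrun and M. Singer, *A Kummer-type construction of self-dual 4-manifolds*, Math. Ann. 300 (1994), 165–180.

[MM1] A. Malchiodi and F. Malizia, *Weyl energy and connected sums of four-manifolds*, arXiv:2505.17752.

[MM2] A. Malchiodi and F. Malizia, *Decreasing Weyl's energy by connected sums with locally conformally flat manifolds*, arXiv:2604.17547.

[T] C. Taubes, *The existence of anti-self-dual conformal structures*, J. Differential Geom. 36 (1992), 163–253.

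[Ta] M. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.
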